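\documentclass[reqno, 11pt, a4paper, oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}

\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\P{\mathbb{P}}
\def\En{\mathcal{E}}
\def\Nc{\mathcal{N}}
\def\Lc{\mathcal{L}}
\def\Dn{\mathsf{D}}
\def\Up{\mathsf{U}}
\def\one{{\bf 1}}

\title{Local uniformity with polynomial bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the local Fourier uniformity conjecture for all bounded multiplicative functions. For large $X$ the dependence between the parameters is polynomial, and in particular we save a power of the length of the intervals.
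\end{abstract}

\maketitle

\section{Introduction}

The aim of this article is to prove the following inverse theorem.

\begin{teo}
\label{1}
There is an absolute constant $C$ for which the following holds. Let $0<\eta\le 1/2$ and $\eta^{-C}\le H\le X$, and assume that $H\log X\ge \exp(\eta^{-C})$. If $g$ is a multiplicative function with $|g|\le 1$ and
\begin{equation}
\label{A}
\int_X^{2X}\sup_{\alpha}\Big|\sum_{x\le n\le x+H}g(n)e(\alpha n)\Big|\,dx\ge \eta HX,
\end{equation}
then $\mathbb{D}(g;\eta^{-C}X^2/H^2,\eta^{-C})^2\le C\log(1/\eta)$.
\end{teo}

We are using the pretentious distance of Granville and Soundararajan \cite{GS} in the form
$$\mathbb{D}(g;T,Q)^2=\inf\sum_{p\le X}\frac{1-\text{Re}(g(p)p^{it}\chi(p))}{p},$$
where $|t|\le T$ and $\chi$ has modulus at most $Q$. Summing instead over $p\le T$, as in \cite{W1}, would add at most $O(1)$ to our bound.

For fixed $\eta$ and $H=X^{\delta}$, a result of this kind was first proved by Matomäki, Radziwi\l\l{} and Tao \cite{MRT}. The sharp range of $t$ was reached in \cite{MRTTZ}, and Walsh \cite{W1} gave the short proof that is our starting point. The local (or Fourier) uniformity conjecture asks for the same conclusion as soon as $H$ is large in terms of $\eta$. The admissible length was lowered to $\exp((\log X)^{5/8+\varepsilon})$ in \cite{MRTTZ} and to $\exp((\log X)^{1/2+\varepsilon})$ by Walsh \cite{W2}. Pilatte \cite{P} reached $\exp((\log X)^{2/5+\varepsilon})$, allowing $\eta\gtrsim(\log\log X)^{-1/2}$, with $|t|\le X^2/H^{2-o(1)}$. Under GRH, Walsh \cite{W3} reached $(\log X)^{K(\eta)}$.

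Theorem \ref{1} contains the conjecture. Moreover, for large $X$ each of its dependencies is best possible up to the value of $C$. By Parseval's identity, every unimodular $g$ satisfies (\ref{A}) with $\eta\sim H^{-1/2}$. A character of prime modulus $q$ satisfies it with $\eta\sim q^{-1/2}$, and $n^{it}$ with $t=KX^2/H^2$, $K \ge 1$, does so with $\eta\sim 1/K$. The indicator of the integers with no prime factor below $z$ has $\eta\sim1/\log z$ and $\mathbb{D}^2\ge\log\log z-O(1)$.

For the Liouville function, the Vinogradov-Korobov region gives $\mathbb{D}(\lambda;X^2,(\log X)^{c})^2\gtrsim\log\log X$ for large $X$. It follows that, for some absolute $c>0$ and all $3\le H\le X$,
\begin{equation}
\label{liou}
\frac{1}{HX}\int_X^{2X}\sup_{\alpha}\Big|\sum_{x\le n\le x+H}\lambda(n)e(\alpha n)\Big|\,dx\lesssim \frac1{H^{c}}+\frac{1}{(\log H+\log\log X)^{c}}.
\end{equation}
Thus we always save a power of $\log H$, and we save a power of $H$ when $H\le\log\log X$. Arguments that rely on prime factors below $H$ cannot save more than about $\log H$, even for a fixed $\alpha$ (see \cite{MRT2,Me}). One would expect the hypothesis on $H\log X$ to be unnecessary, but we have not been able to remove it. It comes from the independence of residues required in Proposition \ref{sub}. We do not treat phases of higher degree.

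As in \cite{W1}, we lift frequencies to larger scales. Instead of keeping one set of primes throughout, we use longer primes as the intervals grow, in the manner of \cite{MR}. The difficulty is to do so with summable losses. Suppose $g$ correlates with a function $\Phi$ made of local linear phases. Given $k$ random primes, we decompose $\Phi$ orthogonally according to the set of those primes through which it lifts, much as in the Efron-Stein decomposition \cite{ES}. The part that lifts through fewer than $2k/3$ of them barely correlates with $g$. Any two of the remaining pieces share $k/3$ primes, so their inner products can be computed on much longer intervals. The process can then be repeated with larger primes and with essentially no increase of the $L^2$ norm. This proves the theorem for $H\ge\exp(\eta^{-C})$.

For smaller $H$, the first lift has to use primes that are far larger than $H$. This requires two new tools. The first is a form of the contagion lemmas of \cite{W1} for very imprecise relations. The second says that a Fourier uniform function stays uniform on most short progressions of large difference. To pass from most progressions to the few that actually occur, we borrow the idea of subsampling from the theory of constraint satisfaction \cite{AFKK,BHHS}, and we use mutual information in the spirit of \cite{T}.

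\subsection{Notation} We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\le CY$ for an absolute constant $C$, and $X\sim Y$ if $X\lesssim Y\lesssim X$. The letter $c$ in an exponent is a small positive absolute constant that may change from line to line. We put $e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance from $x$ to $\Z$. The letters $p$ and $\ell$ denote primes. All choices depending on a real parameter can be, and are, made measurably.

\section{Contagiousness of weak relations}

We shall use Vinogradov's lemma \cite[Lemma 1.1.14]{T0} in the following form. Suppose $0<\epsilon<1/100$, $100\epsilon<\delta<1$ and $\delta N>100$. If $\|n\sigma\|<\epsilon$ for at least $\delta N$ integers $|n|\le N$, then $\|\sigma-a/r\|\lesssim\epsilon/(\delta N)$ for some fraction with $r\lesssim1/\delta$.

\begin{defi}
Let $B\ge\log P\ge1$. A \emph{random prime of type} $(P,B)$ is a random variable $p$ taking values in the primes of $[P,3P]$, with $\P(p=\ell)\le B/\ell$ for every $\ell$. Given $\epsilon>0$, we call $\sigma\in\R/\Z$ \emph{$m$-aliased} if $\|m\sigma\|\le\epsilon<m\|\sigma\|$.
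\end{defi}

Suppose that $\sigma$ is not $m$-aliased, that $N\gtrsim m/\epsilon^2$ and that $J$ is an interval of length $O(N)$. Then for every $m'|m$ and every $a$,
\begin{equation}
\label{riem}
\frac{m'}{N}\sum_{n\in J,\ n\equiv a\,(m')}e(\sigma n)=\frac1N\sum_{n\in J}e(\sigma n)+O(\epsilon).
\end{equation}
Indeed, if $\|m\sigma\|>\epsilon$, both sides are $O(\epsilon)$. Otherwise $e(\sigma n)$ varies by $O(\epsilon)$ over $m$ consecutive integers.

\begin{lema}
\label{v}
Let $p$ be of type $(P,B)$ and let $\epsilon\ge1/P$. If $\|\sigma\|>\epsilon/P$, then $\P(\|p\sigma\|\le\epsilon)\lesssim B\epsilon^{1/2}$. In particular, any fixed $\sigma$ is $p$-aliased with probability $O(B\epsilon^{1/2})$.
\end{lema}

\begin{proof}
Suppose the probability exceeds $C_0B\epsilon^{1/2}$, with $C_0$ large. Then $\|\ell\sigma\|\le\epsilon$ for at least $C_0\epsilon^{1/2}P$ primes $\ell\in[P,3P]$. Hence $\sigma=a/r+O(\epsilon^{1/2}/(C_0P))$, with $a/r$ reduced and $r\lesssim\epsilon^{-1/2}/C_0<P$. If $r>1$, then $\|\ell\sigma\|>\epsilon$ for all these primes. So $r=1$ and $\ell\|\sigma\|=\|\ell\sigma\|\le\epsilon$.
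\end{proof}

By a \emph{representation} of $k$ we mean an identity $k=h_1\ell_1+h_2\ell_2+h_3\ell_3$ with primes $\ell_i\in[P,3P]$ and $0<|h_i|<K$.

\begin{lema}
\label{rep}
Let $\delta$ be small and let $\delta^{-20}\le K\le P^{1/2}$ be an integer. Let $\Nc$ be a set of at least $\delta^2P$ primes in $[P,3P]$. Then every $1\le k\le3P$ has representations, and a proportion $\gtrsim\delta^6$ of them use only primes of $\Nc$.
\end{lema}

\begin{proof}
The products $h\ell$ are distinct, so there are $O(K^2P^2)$ representations in all. With $p$ uniform in $\Nc$, put
$$u(\theta)=\E\sum_{0<|h|<K}\frac{K-|h|}{K^2}e(hp\theta)=\E\Big(\frac{\sin\pi Kp\theta}{K\sin\pi p\theta}\Big)^2-\frac1K.$$
Then $u\ge-1/K$ and $\int u^2\lesssim1/(\delta^2KP)$. If $|u(\theta)|\ge\delta^3$, then $\|p\theta\|\le\delta^{-2}/K$ with probability at least $\delta^3/2$. Lemma \ref{v}, with $B=O(\delta^{-2})$, then gives $\|\theta\|\le\delta^{-2}/(KP)$. Thus the complement of this arc contributes $O(\delta/(KP))$ to $\int u(\theta)^3\cos(2\pi k\theta)d\theta$. On the arc the cosine exceeds $1/2$, and $u\ge1/2$ on a subarc of length $\gtrsim1/(KP)$. The integral is therefore $\gtrsim1/(KP)$, which gives $\gtrsim\delta^6K^2P^2$ representations within $\Nc$.
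\end{proof}

The next result plays the role of \cite[Lemma 2.4]{W1}, where $\epsilon\lesssim P^{-2}$ is needed. Here it is enough for $\epsilon$ to be a large negative power of $B$.

\begin{prop}
\label{cont}
Let $p$ be of type $(P,B)$, let $\epsilon\ge1/P$ and let $\alpha_\ell\in\R/\Z$ be given for each prime $\ell$. There are $\theta_\ell\in\R/\Z$ with $\ell\theta_\ell=\alpha_\ell$ and the following properties.

(i) For every $\beta$, the element $\theta_p-\beta$ is $p$-aliased with probability $O(B\epsilon^c)$.

(ii) Let $q$ be an independent random prime of type $(Q,B)$, with $\epsilon\ge1/Q$, and let $\beta_\ell\in\R/\Z$ be arbitrary. Then there are $\theta'_\ell$ with $\ell\theta'_\ell=\beta_\ell$ such that $\theta_p-\theta'_q$ is $pq$-aliased with probability $O(B\epsilon^c)$.
\end{prop}

\begin{proof}
We may assume that $\delta=\epsilon^{1/100}$ is small and that $B\le1/\delta$. We assign the $\theta_\ell$ greedily. Suppose there is a $\gamma$ for which the unassigned primes with $\|\ell\gamma-\alpha_\ell\|\le\epsilon$ have probability at least $\epsilon^{1/4}$. We then give each of them a $\theta_\ell$ within $\epsilon/\ell$ of $\gamma$, and repeat. This stops after at most $\epsilon^{-1/4}$ rounds, and the remaining $\theta_\ell$ are chosen arbitrarily.

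The remaining primes contribute at most $\epsilon^{1/4}$ to (i). If $\ell$ was assigned to $\gamma$ and $\theta_\ell-\beta$ is $\ell$-aliased, then $\|\ell(\gamma-\beta)\|\le2\epsilon$ and $\|\gamma-\beta\|>2\epsilon/P$. Applying Lemma \ref{v} to each $\gamma$ proves (i).

For (ii), let $\Nc_q$ be the set of primes $\ell\in[P,3P]$ with $\|q\alpha_\ell-\ell\beta_q\|\le\epsilon$. Aliasing requires $p\in\Nc_q$, so we may discard those $q$ with $\P_p(p\in\Nc_q)<\delta$. For the others $|\Nc_q|\ge\delta^2P$. Fix real representatives, and for $\ell\in\Nc_q$ let $j(\ell)$ be the integer with
\begin{equation}
\label{j}
\Big|\alpha_\ell-\frac{\ell\beta_q+j(\ell)}{q}\Big|\le\frac{\epsilon}{q}.
\end{equation}
Let $K=\lfloor\epsilon^{-1/2}\rfloor$. Call a relation $\sum h_i\ell_i=0$ with $\sum|h_i|\le12K$ \emph{rich} if all its primes lie in $\Nc_q$ with probability at least $\delta^{20}$. In that event $\sigma=\sum h_i\alpha_{\ell_i}$ satisfies $\|q\sigma\|\le12K\epsilon$. For a rich relation, Lemma \ref{v} therefore gives $\|\sigma\|\le12K\epsilon/Q$. By (\ref{j}), it follows that $\sum h_ij(\ell_i)\equiv0\pmod q$ whenever all the $\ell_i$ lie in $\Nc_q$.

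Given $q$, choose independently for each $k\le3P$ a uniformly random representation $\rho_k$ within $\Nc_q$, and let $J_k=\sum h_ij(\ell_i)$ be the corresponding sum. To a prime $p\in\Nc_q$ we attach $O(\log P)$ relations. One is $p=\rho_p$. The others are $\rho_k=2\rho_{\lfloor k/2\rfloor}+(k\bmod2)\rho_1$, for $k=\lfloor p/2^i\rfloor\ge2$. If they are all rich, then $j(p)\equiv pJ_1\pmod q$.

Each relation involves at most three representations. By Lemma \ref{rep}, their law has density $O(\delta^{-18})$ with respect to that of unrestricted representations, which does not depend on $q$. A fixed relation that is not rich lies in $\Nc_q$ with probability less than $\delta^{20}$. So the probability that $p\in\Nc_q$ and that one of its relations is not rich is $O(\delta^2\log P)=O(\delta)$.

Fix a choice of the $\rho_k$ achieving this bound and put $\theta'_q=(\beta_q+J_1)/q$. Outside an event of probability $O(\delta)$, if $p\in\Nc_q$ then $\|p(\theta_p-\theta'_q)\|\le\epsilon/q$. By (i) we may also assume that $\theta_p-\theta_q'$ is not $p$-aliased, and then $pq\|\theta_p-\theta'_q\|\le\epsilon$.
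\end{proof}

\section{Uniformity along sparse progressions}

We begin with a correlation estimate for divisor sums.

\begin{lema}
\label{corr}
Let $m\le M$ be a product of $k$ independent random primes of types $(P_l,B)$, with all $P_l\ge P$. Let $\mu(n)=\E\, c(m)(m\one_{m|n}-1)$, where $|c|\le1$ and $c$ is supported on squarefree numbers. If $s\le16$, $|h_1|,\ldots,|h_s|\le N$ and $J$ is an interval, then
$$\sum_{n\in J}\prod_{i=1}^s\mu(n+h_i)\lesssim(2kB)^{O(k)}\rho|J|+M^{32},$$
with $\rho=(\log 2N)/P$ if the $h_i$ are distinct and $\rho=1$ otherwise. Any of the factors may be conjugated.
\end{lema}

\begin{proof}
Expand with independent copies $m_1,\ldots,m_s$. Replacing the sum by $|J|$ times the mean over a period costs $O(M^{32})$. This mean vanishes if the $m_i$ are pairwise coprime, which fails with probability $O(k^2B/P)$.

List the $sk$ primes in order. Let $\pi_j$ be the $j$th prime if it repeats an earlier one and divides $D=\prod_{i<i'}(h_i-h_{i'})$, and let $\pi_j=1$ otherwise. By the Chinese remainder theorem the mean is at most $2^s\prod\pi_j$. Given the earlier primes, $\pi_j$ has expectation at most $1+skB$, and this gives the bound with $\rho=1$. If $\prod\pi_j>1$, there is a first prime dividing $D$. When $D\neq0$, each prime does so with probability $O(B(\log 2N)/P)$. Conditioning on the position of the first one gives the other bound.
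\end{proof}

For $\Theta$ supported on an interval of length $N$, put
$$\widehat\Theta_{m,a}(\theta)=\frac mN\sum_{n\equiv a\,(m)}\Theta(n)e(-\theta n),\qquad\|\Theta\|_{m,a}=\sup_\theta|\widehat\Theta_{m,a}(\theta)|.$$
When $m=1$ we write $\widehat\Theta$ and $\|\Theta\|_u$. With $a$ uniform modulo $m$, let
\begin{align*}
\En(m)&=\E_a\,N\int_0^{1/m}|\widehat\Theta_{m,a}|^4\\
&=\frac{m^2}{N^3}\sum_{n,j,j'}\Theta(n)\overline{\Theta(n+jm)\Theta(n+j'm)}\Theta(n+(j+j')m).
\end{align*}
For $|\Theta|\le1$ and $m\lesssim N$, the inequalities of Bernstein and Parseval give
\begin{equation}
\label{triv}
\E_a\|\Theta\|_{m,a}^4\lesssim\En(m)\lesssim\min(1,m^2\|\Theta\|_u^2).
\end{equation}
It is essential that no constant factor multiplies $\En(1)$ in the next lemma.

\begin{lema}
\label{hl}
If $|\Theta|\le1$, $p$ is of type $(P,B)$ and $N\ge P^5$, then $\E\max(\En(p)-\En(1),0)\lesssim BP^{-c}$.
\end{lema}

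\begin{proof}
Let $\mathcal A$ be the set of primes $\ell \in [P,3P]$ with $\En(\ell)>\En(1)$. Independently for each $\ell\in\mathcal A$, choose $a_\ell$ uniformly modulo $\ell$, and then choose $\beta_\ell\in[0,1/\ell)$ with density $\frac N4|\widehat\Theta_{\ell,a_\ell}|^3$. This density has mass at most $1$. With the remaining probability, and for all $\ell\notin\mathcal A$, we call $\ell$ inactive.

Apply Proposition \ref{cont} with $\alpha_\ell=\ell\beta_\ell$ and $\epsilon=1/P$. Let $c_\ell$ be the phase of $\widehat\Theta_{\ell,a_\ell}(\theta_\ell)$, or $0$ if $\ell$ is inactive. Averaging over $p$ and all these choices, put
$$\Xi(n)=\E\,c_p\,p\one_{n\equiv a_p\,(p)}e(\theta_pn),\qquad\Xi^\sharp(n)=\E\,c_p\,e(\theta_pn).$$
Expand $\frac1N\sum|\Xi-\Xi^\sharp|^2$ over our interval, using an independent copy of the choices with prime $q$. The case $p=q$ contributes $O(B/P)$. Otherwise, by (\ref{riem}), the terms with moduli $p$ and $1$ cancel thanks to part (i), and those with moduli $pq$ and $q$ cancel thanks to part (ii). So this mean square is $O(BP^{-c})$.

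By construction, $\frac1N\sum\Theta\overline\Xi=\frac14\E\one_{p\in\mathcal A}\En(p)$. On the other hand, since $xy^3\le\frac14x^4+\frac34y^4$,
\begin{align*}
\Big|\frac1N\sum\Theta\overline{\Xi^\sharp}\Big|&\le\E\,\one_{p\in\mathcal A}\frac N4\int_0^{1/p}|\widehat\Theta_{p,a_p}(\beta)|^3\max_r|\widehat\Theta(\beta+r/p)|\,d\beta\\
&\le\frac14\E\,\one_{p\in\mathcal A}\Big(\frac34\En(p)+\frac14\En(1)\Big).
\end{align*}
Comparing the two expressions concludes the proof.
\end{proof}

\begin{prop}
\label{dense}
If $|\Theta|\le1$, $\|\Theta\|_u\le\tau$ and $1\le M\le N$, then
$$\overline\En(M):=\sum_{M\le m\le3M}\frac{\En(m)}{m}\lesssim\big((M/N)^c+\tau^c\big)\log 2N.$$
\end{prop}

\begin{proof}
We may assume that $M/N$ and $\tau$ are small. If $M\le\tau^{-1/2}$, the claim follows from (\ref{triv}). Otherwise let $P=\min(M,N/M)^{1/100}$. We claim that for some prime $p\in[P,3P]$,
\begin{equation}
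\label{desc}
\overline\En(M)\le\overline\En(M/p)+O(P^{-c}\log N).
\end{equation}
Iterating this until $M\le\tau^{-1/2}$ proves the proposition, because $\min(M,N/M)$ first increases and then decreases, at least geometrically.

Let $p$ be uniform among the primes of $[P,3P]$ and let $\mu(m)=\E(p\one_{p|m}-1)$. Applying Lemma \ref{hl} to $\Theta$ on each residue class modulo $m'$, we get
$$\sum_{M\le m\le3M}\frac{(1+\mu(m))\En(m)}{m}=\E\sum_{M\le pm'\le3M}\frac{\En(pm')}{m'}\le\E\,\overline\En(M/p)+O(P^{-c}).$$
To remove $\mu$, put $\mu^*(m)=(m/M)\mu(m)\one_{M\le m\le3M}$. By the second formula for $\En$, it suffices to show that
$$\frac1{NM}\sum_{n,m}\mu^*(m)\prod_{i=0}^3\Theta_i(n+j_im)\lesssim P^{-c}\log N,$$
where $\Theta_i\in\{\Theta,\overline\Theta\}$, $j_0=0$ and $j_i\lesssim N/M$. Substitute $m=m_0+\cdots+m_3$ and $n=n'-\sum j_im_i$, averaging over $1\le m_1,m_2,m_3\le M$. Then $n'$ takes $O(N)$ values and the $i$th factor does not depend on $m_i$. By four applications of the Cauchy-Schwarz inequality, the sixteenth power of our sum is
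$$\lesssim M^{-8}\sum_{m_i^0,m_i^1}\ \prod_{\omega\in\{0,1\}^4}\mu^*(m_0^{\omega_0}+\cdots+m_3^{\omega_3}).$$
Fix $m_0^1-m_0^0$ and the variables with $i\ge1$. The sixteen shifts are distinct outside a proportion $O(1/M)$ of the choices. Lemma \ref{corr} and partial summation in $m_0^0$ now give (\ref{desc}).
\end{proof}

In our application only one residue class occurs for each modulus, and the function depends on these classes. The next result deals with this.

\begin{prop}
\label{sub}
Let $p,q$ be independent of types $(P,B)$ and $(Q,B)$, with $P\le Q$. Let $2\le L\le Q$ and $N=\lfloor LQ\rfloor$, and let $x$ be uniform modulo the product of the primes up to $3Q$. Let $|c_\ell|\le1$ and $\theta_\ell$ be arbitrary functions of $x$, and put
$$\Theta_\ell(n)=c_\ell(\ell\one_{\ell|x+n}-1)e(\theta_\ell n)\one_{1\le n\le N}.$$
If $\|\E_p\Theta_p\|_u\le\tau$ for all $x$, then
$$\E_{x,q}\|\E_p\one_{p\ne q}\Theta_p\|_{q,-x}\lesssim B^{O(1)}(\tau+1/L)^c.$$
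\end{prop}

\begin{proof}
The left side is $O(1)$, so we may assume $\tau+1/L$ is small. Let $r$ be a large constant, $\delta=(\tau+1/L)^{1/4r}$ and $s=\lceil\delta Q\rceil$. Rounding the $c_\ell$ and $\theta_\ell$ to precision $N^{-3}$ is harmless. Take independent copies ${\bf p}=(p_1,\ldots,p_s)$ of $p$, and put
$$\Xi=\frac1s\sum_i\Theta_{p_i},\qquad U=\Big\|\frac1s\sum_{p_i\ne q}\Theta_{p_i}\Big\|_{q,-x}.$$
By convexity it suffices to bound $\E U$. Given $q$ and $x\bmod q$, the quantities $\frac{\ell q}N|\{n\le N:\ell q|x+n\}|$ with $\ell\ne q$ are independent. They have mean $O(1)$ and size $O(1+P/L)$. Hence
$$\E U^2\lesssim1+(1/s+B/P)(1+P/L)\lesssim B.$$

Given ${\bf p}$, there are only $N^{O(s)}$ possibilities for $\Xi$. Since the residues $x\bmod\ell$ are independent, their conditional mutual informations with $\Xi$ satisfy $\sum_\ell I(x\bmod\ell;\Xi\,|\,{\bf p})\lesssim sB$. The average of these informations over $\ell=q$ is thus $O(\delta B^2)$. By Pinsker's inequality we can couple $-x\bmod q$ with a residue $a$ that is uniform given $({\bf p},\Xi,q)$, so that they differ with probability $O(B\delta^{1/2})$. Also, $q$ occurs in ${\bf p}$ with probability $O(B\delta)$. The Cauchy-Schwarz inequality now gives
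$$\E U\le\E\|\Xi\|_{q,a}+O(B\delta^{1/4}).$$

Each $\|\Theta_\ell\|_u$ is $O(1)$. Hoeffding's inequality on a net of $N^{O(1)}$ frequencies therefore gives $\E\|\Xi\|_u\le\tau+O((B/s)^{1/2})\lesssim B\delta^r$. Moreover,
$$|\Xi(n)|\le\nu(n):=1+\frac1s\sum_ip_i\one_{p_i|x+n}.$$
When we expand $\E\nu(n)^{r+2}$, a factor repeats an earlier prime with probability $O(1/s+B/P)$, and then costs $O(P)$. Thus $\E\nu(n)^{r+2}\lesssim(B/\delta)^{r+2}$. Deleting the $n$ with $\nu(n)>\delta^{-2}$ hence changes $\E\|\Xi\|_u$ and $\E\|\Xi\|_{q,a}$ by $O(B^{r+2}\delta^r)$. Applying (\ref{triv}) and Proposition \ref{dense} to what remains of $\delta^2\Xi$, we get
$$\E\|\Xi\|_{q,a}\lesssim B^{O(1)}\delta^{-2}(L^{-c}+\delta^{rc}),$$
where $c$ does not depend on $r$. This is $O(B^{O(1)}\delta)$ if $r$ is large enough.
\end{proof}

\section{The recursion}

Put $R=X/H$ and call the intervals $I_y=[y,ye^{1/R})$ \emph{windows}. For functions on $\N$ we use the inner product $\langle f,F\rangle=\sum f(n)\overline{F(n)}/n$ and its norm $\|\cdot\|_2$. The operators
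$$\Dn_mF(n)=F(mn),\qquad\Up_mf(n)=m\one_{m|n}f(n/m)$$
are adjoint. Let $\|F\|_W$ be the infimum of those $K$ such that, on every window, $F$ equals a sum $\sum c_ie(\alpha_in)$ with $\sum|c_i|\le K$. With $J$ ranging over intervals, let
$$\|f\|_U=\int_0^\infty\sup_{J\subseteq I_y,\,\alpha}R\,\Big|\sum_{n\in J}\frac{f(n)e(-\alpha n)}{n}\Big|\,\frac{dy}{y}.$$
We call the quantities under the supremum the \emph{local coefficients} of $f$. Each $n$ lies in $I_y$ for a set of $y$ of logarithmic measure $1/R$, and dilations permute the windows. Therefore
\begin{equation}
\label{norms}
\begin{gathered}
|\langle f,F\rangle|\le\|f\|_U\|F\|_W,\qquad\|FG\|_W\le\|F\|_W\|G\|_W,\\
\|\Dn_mF\|_W\le\|F\|_W,\qquad\|\Up_mf\|_U=\|f\|_U.
\end{gathered}
\end{equation}
A function \emph{lives at scale} $Y$ if it is supported on $n\sim Y$. In that case $\|f\|_U\lesssim\|f\|_2$, and multiplication by $Y/n$ changes its $W$-norm by a bounded factor.

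Multiplicativity enters through the following version of Ramaré's identity.

\begin{lema}
\label{ram}
Let $w$ be large, $w\le a$ and $aw\le\log X$. Summing over the primes with $a\le\log p<aw$, put $\Lc=\sum1/p$ and $\bar A=\Lc^{-1}\sum g(p)\Up_p/p$. For each integer $1\le L\le\Lc/20$ there is a function $b$ with $|b|\le(10/9)^L$ and
$$\|(g-\bar A^Lb)\one_{[e^{-4}X,e^4X]}\|_2\lesssim w^{-c}.$$
\end{lema}

\begin{proof}
Let $\omega(n)$ count the primes of this range that divide $n$, and take
$$b(n)=\frac{g(n)\Lc^L\one_{\omega(n)\ge0.9\Lc}}{(\omega(n)+1)\cdots(\omega(n)+L)}.$$
Then $|\bar A^Lb|\le e^{\omega}$. If $n$ is not divisible by the square of one of these primes, then $\bar A^Lb(n)=g(n)\one_{\omega(n)\ge0.9\Lc+L}$. The other $n$ have density $O(e^{-a})$. For fixed $z>0$, the mean of $z^{\omega(n)}$ is $O(e^{(z-1)\Lc})$ by \cite[Theorem 01]{HT}. Since $\Lc=\log w+O(1)$, it remains to use this with $z=0.95$ and with $z=e^4$.
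\end{proof}

We now fix a large parameter $Z\le(\log X)/100$. A quantity is \emph{moderate} if it is at most $\exp(O(Z^{1/2}))$, and \emph{negligible} if it is $O(\exp(-cZ^{9/10}))$. We write $a\approx b$ if $a-b$ is negligible, and $f\equiv f'$ if $\|f-f'\|_U$ is negligible. All scales will be at least $Xe^{-Z/4}$, and a scale $Y$ is \emph{high} if $Y\ge Re^{Z/2}$. A function is \emph{tame} if it lives at some scale and has moderate $W$-norm.

An \emph{index} $l$ consists of the following data:
\begin{itemize}
\item an interval, called its \emph{cell}, whose left endpoint $P_l$ satisfies $Z^{9/10}\le\log P_l\le Z/100$;
\item a random prime $p_l$ of type $(P_l,Z^2)$ lying in the cell;
\item a random number $\zeta_l$ of modulus one, which may depend on $p_l$.
\end{itemize}
Distinct indices are independent. We never use more than $Z^{1/10}$ of them at once, and their cells always have total logarithmic length $O(1)$. For a set $S$ of indices, let $m_S,P_S,\zeta_S$ be the products of the $p_l,P_l,\zeta_l$, so that $m_S\sim P_S$. Put
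$$\Delta_S=\overline{\zeta_S}\,\Dn_{m_S},\qquad A_S=\E\,\zeta_S\Up_{m_S}=\prod_{l\in S}A_l.$$
Then $\E\Delta_S=A_S^*$, and $A_S$ does not increase the $U$-norm.

\begin{lema}
\label{samp}
If $G$ is tame and lives at a high scale $YP_S$, then $\E|\langle\Dn_{m_S}G,1\rangle-\langle G,1\rangle|$ is negligible.
\end{lema}

\begin{proof}
We remove the primes one at a time for as long as the scale stays high, and then remove the others all at once. As $Y\ge Re^{-Z/4}$, this reduces us to the case $m_S\le e^Z$. The probability that $m_S$ is not squarefree is negligible. So we must bound $\sum G(n)\mu(n)/n$, with $\mu$ as in Lemma \ref{corr}.

Let $N=\lfloor e^{Z/4}\rfloor$. Intervals of length $N$ at this scale lie inside windows. Hence the sum is at most a moderate multiple of the average, over $x\lesssim YP_S$, of
$$\sup_\alpha\Big|\frac1N\sum_{n\le N}\mu(x+n)e(\alpha n)\Big|.$$
The fourth power of this supremum is
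$$\lesssim N^{-3}\sum_{\substack{n_1+n_2=n_3+n_4\\ 1 \le n_i\le N}}\mu(x+n_1)\mu(x+n_2)\overline{\mu(x+n_3)\mu(x+n_4)},$$
and the average of this is negligible by Lemma \ref{corr}.
\end{proof}

At the first step we may need functions that depend on two further primes. An \emph{initial pair} consists of independent random primes $p_*,q_*$ of types $(P,Z^3)$ and $(Q,Z^3)$, with $e^Z\le P\le Q\le(\log X)^{1/2}$. For a function depending on such a pair, we define the $W$-norm and tameness with $c(p_*)d(q_*)e(\alpha n)$, where $|c|,|d|\le1$, in place of $e(\alpha n)$.

\begin{lema}
\label{pair}
Let $G$ be a tame function depending on an initial pair, living at a scale $Y\ge XPQe^{-Z/4}$. Then $\E\langle\Dn_{p_*q_*}G,1\rangle\approx\E\langle G,1\rangle$.
\end{lema}

\begin{proof}
We drop the asterisks and discard the event $p=q$. Let $L=e^{Z/2}$ and $N=\lfloor LQ\rfloor$. As before, it suffices to bound the average over $x\lesssim Y$ of
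$$\sup_{c,d,\alpha}\Big|\E\,\one_{p\ne q}c(p)d(q)\frac1N\sum_{n\le N}(pq\one_{pq|x+n}-1)e(\alpha n)\Big|.$$
Write the bracket as $q\one_{q|x+n}(p\one_{p|x+n}-1)+(q\one_{q|x+n}-1)$. By Lemma \ref{v} and (\ref{riem}) with $\epsilon=L^{-1/2}$, the second term gives a negligible contribution. For the same reason, Proposition \ref{sub} applies to the first term with $\theta_\ell=0$ and a negligible $\tau$. Here we use that the product of the primes up to $3Q$ is less than $X$.
\end{proof}

We next lift a function to a larger scale.

\begin{lema}
\label{lift}
Let $F$ be tame at a high scale and let $l$ be an index. There is a function $F^l\equiv A_lF$ with $\|F^l\|_W\lesssim Z\|F\|_W$, such that $A_j^*F^l\equiv A_lA_j^*F$ for every other index $j$. It is supported within logarithmic distance $2/Z$ of the product of the cell and the support of $F$. The same holds for functions of an initial pair, with the equivalences valid for each value of the pair.
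\end{lema}

\begin{proof}
Take the piecewise linear partition of unity $(\omega_i)$ with nodes $e^{i/ZR}$, keeping only the functions that meet the product set in the statement. On the support of $\omega_i$, for $\ell|n$, we can write $F(n/\ell)=2\|F\|_W\,\E\,c_\ell e(\alpha_\ell n/\ell)$ with random $|c_\ell|\le1$ and $\alpha_\ell$. Apply Proposition \ref{cont} to each outcome, with $p=p_l$ and $\epsilon=\exp(-Z^{9/10})$. Put
$$F_i(n)=2\|F\|_W\,\E\,\zeta_lc_pe(\theta_pn),\qquad F^l=\sum_i\omega_iF_i.$$
A window meets $O(Z)$ of the $\omega_i$, and $\|\omega_i\|_W\lesssim1$. This gives the bound on the norm.

Let $q=1$ or $q=p_j$. The function $\Up_q(A_l\Dn_qF-\Dn_qF^l)$ equals
$$2\|F\|_W\sum_i\omega_i(n)\,\E\,\zeta_lc_p\,(pq\one_{pq|n}-q\one_{q|n})e(\theta_pn),$$
where the expectation depends on $i$ and keeps $q$ fixed. When we test this against a frequency depending on $q$, we are free to shift that frequency by multiples of $1/q$. So Proposition \ref{cont}, (\ref{riem}) and partial summation show that its $U$-norm is negligible on average over $q$. Both equivalences now follow from (\ref{norms}). Factors $c(p_*)d(q_*)$ are simply carried along in the $c_\ell$, since they do not affect the $\theta_\ell$.
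\end{proof}

Lifting through the indices of $S$ in turn, we obtain a tame function $F^S\equiv A_SF$. In particular $(F^S)^T\equiv F^{S\cup T}$ for disjoint $S$ and $T$. By (\ref{norms}), equivalent functions have the same inner product with any tame function, up to a negligible error.

\begin{lema}
\label{gram}
Let $F,G$ be tame and live at scales $YP_S$ and $YP_T$. If $YP_{S\cap T}$ is high, then
$$\E\langle\Delta_SF,\Delta_TG\rangle\approx\langle F^{T\setminus S},G^{S\setminus T}\rangle.$$
\end{lema}

\begin{proof}
Condition on the indices outside $S\cap T$, and apply Lemma \ref{samp} to $\Delta_{S\setminus T}F\cdot\overline{\Delta_{T\setminus S}G}$. This reduces us to the case where $S$ and $T$ are disjoint and $Y$ is high.

Let $l\in T$, write $S=\{1,\ldots,s\}$ and put $F_i=A_i^*\cdots A_1^*F$. By Lemma \ref{lift}, $B_i=F_i^l-A_i^*F_{i-1}^l$ is tame and $B_i\equiv0$. So $\|B_i\|_2^2\le\|B_i\|_U\|B_i\|_W$ is negligible. By convexity and Lemma \ref{samp} applied to $|B_i|^2$, the norm $\|A_s^*\cdots A_{i+1}^*B_i\|_2$ is negligible too. Summing over $i$ gives $A_lA_S^*F\equiv F_s^l\equiv A_S^*F^l$. Repeating this for each $l\in T$, we find that $A_TA_S^*F\equiv A_S^*F^T$. Therefore
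$$\langle A_S^*F,A_T^*G\rangle\approx\langle A_S^*F^T,G\rangle=\langle F^T,A_SG\rangle\approx\langle F^T,G^S\rangle.\qedhere$$
\end{proof}

The scale $Y$ in this lemma need not be high. This is what will let us use primes larger than $H$.

\begin{defi}
A \emph{test function of height $Z$ and width $s\le4$} is a random function $\Phi$ of one of the following two forms.

(a) $\Phi=\sum_{S\in\mathcal F}\Delta_S\Psi_S$. Here $\mathcal F$ is a family of subsets of a set of at most $Z^{1/20}$ indices. The cells may themselves be random, in which case the definition of an index applies conditionally on them. The functions $\Psi_S$ depend only on the cells. We require that $XP_{S\cap S'}\ge Re^Z$ for all $S,S'\in\mathcal F$, that $\sum\|\Psi_S\|_W\le\exp(Z^{1/10})$, and that $\Psi_S$ is supported in $m_S[e^{-s}X,e^sX]$ for every value of $m_S$.

(b) $\Phi=\Dn_{p_*q_*}\Psi$. Here $\Psi$ is a function of an initial pair, with $\|\Psi\|_W\le\exp(Z^{1/10})$, and it is supported in $p_*q_*[e^{-s}X,e^sX]$.
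\end{defi}

Let $\Phi$ be such a function. Let $w\le Z^{1/100}$ be a sufficiently large multiple of $3$ with $s+2/w\le4$, and let $k=w^3$. Divide the range $Z/w^2\le\log p<Z/w$ into cells of equal logarithmic length, between $w^{-4}/2$ and $w^{-4}$. A \emph{new index} is obtained by drawing a prime $p$ from this range with probability proportional to $1/p$, recording its cell, and drawing $\zeta$ of modulus one with conditional mean $g(p)$. Conditionally on its cell this is an index, by the prime number theorem.

For a set $T$ of new indices, put $\Phi_T=\Delta_T\widetilde\Phi_T$. Here $\widetilde\Phi_T=\sum_S\Delta_S\Psi_S^T$ in case (a), and $\widetilde\Phi_T=\Dn_{p_*q_*}\Psi^T$ in case (b). Define coefficients $\lambda_T$ by
\begin{equation}
\label{lam}
\one_{b_1+\cdots+b_k\ge2k/3}=\sum_{T\subseteq\{1,\ldots,k\}}\lambda_T\prod_{l\in T}b_l\qquad(b\in\{0,1\}^k).
\end{equation}
Then $\sum|\lambda_T|\le3^k$, and $\lambda_T=0$ unless $|T|\ge2k/3$. Take $k$ independent new indices, write $\E_0$ for the average over the randomness of $\Phi$, and put
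$$\Psi'_T=\lambda_T\E_0\widetilde\Phi_T,\qquad\Phi'=\sum_{|T|\ge2k/3}\Delta_T\Psi'_T.$$

\begin{prop}
\label{it}
$\Phi'$ is a test function of height $2Z$ and width $s+2/w$. Up to a negligible error, $\E\|\Phi'\|_2^2\le\E\|\Phi\|_2^2$. Furthermore,
$$\E\langle g,\Phi'\rangle=\E\langle g,\Phi\rangle+O\big(w^{-c}(1+\E\|\Phi\|_2^2)\big).$$
\end{prop}

\begin{proof}
Any two of the sets $T$ share at least $k/3$ indices, so $P_{T\cap T'}\ge e^{wZ/3}\ge e^{2Z}$. The total $W$-norm grows by a factor $O(Z)^k\le\exp(Z^{1/20})$, and each lift adds at most $2w^{-4}$ to the width. This proves the first claim.

Apply Lemma \ref{ram} to the new range of primes, with $L=\lfloor\Lc/20\rfloor$, and add a set $V_0$ of $L$ further new indices. Let $V$ be $\emptyset$ or $V_0$, and let $T,T'$ be sets of new indices disjoint from $V$. We claim that
\begin{equation}
\label{mom}
\E\langle A_V^*\Phi_T,A_V^*\Phi_{T'}\rangle\approx\mu_{|T\cup T'\cup V|}
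\end{equation}
for some numbers $\mu_0,\ldots,\mu_{k+L}$.

Condition on all the cells, and replace the two operators $A_V^*$ by independent copies of $\Delta_V$. The resulting functions live at scale $Y=X/P_V\ge Xe^{-Z/4}$. In case (a), $YP_{S\cap S'}$ is high. So by Lemma \ref{gram}, with $E=T\cup T'\cup V$, the left side of (\ref{mom}) is
$$\approx\sum_{S,S'\in\mathcal F}\E\big\langle\Psi_S^{(S'\setminus S)\cup E},\Psi_{S'}^{(S\setminus S')\cup E}\big\rangle.$$
In case (b), we first remove $\Dn_{p_*q_*}$ by Lemma \ref{pair}. Applying Lemma \ref{gram} for each value of the pair, we then obtain $\E\|\Psi^E\|_2^2$. The new cells are independent and identically distributed, so these quantities depend only on $|E|$. This proves (\ref{mom}).

Let $\mathbf M$ be the linear functional on functions of $b\in\{0,1\}^{k+L}$ that sends $\prod_{l\in T}b_l$ to $\mu_{|T|}$. Let $h\mapsto\Phi[h]$ be the linear map that sends the same monomial to $\Phi_T$. Since $b_l^2=b_l$, (\ref{mom}) says that
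\begin{equation}
\label{M}
\E\|A_V^*\Phi[h]\|_2^2\approx\mathbf M\Big(h\prod_{l\in V}b_l\Big)
\end{equation}
for every indicator function $h$ that does not depend on the coordinates in $V$. Taking $V=\emptyset$, we see that up to negligible errors $\mathbf M$ is a nonnegative measure of total mass $\E\|\Phi\|_2^2$. It is invariant under permutations of the coordinates.

Let $h$ be the function in (\ref{lam}). Then $\Phi'=\E_0\Phi[h]$, and the second claim follows from (\ref{M}) by convexity.

Finally, put $\Phi^-=\Phi[1-h]=\Phi-\Phi[h]$. On the support of $1-h$, at most $2k/3+L\le\frac34(k+L)$ coordinates equal $1$. Given the number of such coordinates, symmetry shows that they include $V_0$ with probability at most $(3/4)^L$. Thus, up to negligible errors,
$$\E\|\Phi^-\|_2^2\le\E\|\Phi\|_2^2,\qquad\E\|A_{V_0}^*\Phi^-\|_2^2\le(3/4)^L\,\E\|\Phi\|_2^2.$$
The average of $A_{V_0}$ over its cells is $\bar A^L$. Hence Lemma \ref{ram} gives
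$$|\E\langle g,\Phi^-\rangle|\lesssim(10/9)^L\,\E\|A_{V_0}^*\Phi^-\|_2+w^{-c}\,\E\|\Phi^-\|_2.$$
As $\frac{10}9(\frac34)^{1/2}<1$ and $L\sim\log w$, the last claim follows.
\end{proof}

\section{Starting the recursion}

From now on we assume the hypotheses of Theorem \ref{1}. Replacing $\eta$ by a fixed power, we may suppose that it is small. By a \emph{superposition} we mean a function
\begin{equation}
\label{sup}
F(n)=R\int v(y)\one_{J_y}(n)e(\alpha_yn)\frac{dy}{y},
\end{equation}
where the $J_y\subseteq I_y$ are intervals and $v$ is bounded and supported on $y\sim Y$ for some $Y$. It satisfies $|F|\lesssim1$ and $\|F\|_W\lesssim\log(Y/R)$.

\begin{prop}
\label{seed}
Let $C_1$ be given, and let $C$ be large in terms of $C_1$. There exist $\eta^{O_{C_1}(1)}\le\delta\le\eta$, an integer $J\ge0$ with $Z=2^{-J}(\log X)/100\ge\delta^{-C_1}$, and a test function $\Phi$ of height $Z$ and width $3$, such that $|\E\langle g,\Phi\rangle|\ge\delta$. Moreover, either $\Phi$ is a superposition, or it has the form (b) with $\Psi$ a superposition for each value of the pair.
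\end{prop}

\begin{proof}
Since $[x,x+H]\subseteq I_x$ for $x\ge X$, partial summation in (\ref{A}) gives $\|g\one_{[X,3X]}\|_U\gtrsim\eta$. So some superposition $\Phi$ supported in $[X,3X]$ has $|\langle g,\Phi\rangle|\gtrsim\eta$. It is a test function of the form (a), with no indices, for some admissible $Z\sim\log H$. This suffices if $H\ge\exp(\eta^{-C_2})$, with $C_2$ large in terms of $C_1$.

Assume then that $\log H\le\eta^{-C_2}$. Call a quantity \emph{large} if it is at least $\eta^{O(1)}$, with exponents depending only on $C_2$. Let $w=\lfloor\eta^{-C_3}\rfloor$, where $C_3$ is large in terms of $C_2$ and $C$ is large in terms of $C_3$. Divide $w\le\log p<w^2$ into cells of logarithmic length $1$. In each cell take a random prime $p$ with probabilities proportional to $1/p$, and put $A=\E\,g(p)\Up_p$. These primes have $B=O(w^2)$, and our hypotheses give $H\le p\le(\log X)^{1/2}$. Errors of the form $B^{O(1)}H^{-c}$ are $O(1/w)$.

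\emph{Step 1.} We show that if $F$ is supported in $[e^{-2}X,e^2X]$ and $\|F\|_W\le1$, then
\begin{equation}
\label{leap}
|\langle g,F\rangle|\lesssim\max_A\|AF\|_U^{1/2}+w^{-c}.
\end{equation}
By Lemma \ref{ram} with $L=1$, it suffices to prove that $\|A^*F\|_2^2\lesssim\|AF\|_U+1/w$ for each cell $[P,eP)$. With $p,q$ independent in this cell,
$$\|A^*F\|_2^2=\E\,\one_{p\ne q}\,g(p)\overline{g(q)}\sum_rpq\one_{pq|r}\frac{F(r/p)\overline{F(r/q)}}{r}+O(B/P).$$
We average over the intervals $x<r\le x+N$, with $N=\lfloor HP/10\rfloor$. Each of them lies in a window. On it, for $\ell|r$, the function $F(r/\ell)$ is an average of functions $2c_\ell e(\alpha_\ell r/\ell)=2c_\ell e(\theta_\ell r)$ with $|c_\ell| \le 1$. Here the $\theta_\ell$ are given by Proposition \ref{cont} with $\epsilon=H^{-1/2}$. Similarly, $XP\,\overline{F(r/q)}/r$ is a bounded average of linear phases.

By part (i) of that proposition and (\ref{riem}), Proposition \ref{sub} applies with $\tau\lesssim BH^{-c}$. It allows us to replace $p\one_{p|r}e(\theta_pr)$ by $e(\theta_pr)$, at a total cost of $O(1/w)$. What remains on each interval is an average of correlations of $AF$ with linear phases, and the total is $O(\|AF\|_U)$. This proves (\ref{leap}).

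We record what this gives for a function $F$ as in (\ref{sup}) with $J_y=I_y$, or for an average of such functions. If $\langle g,F\rangle$ is large, then so is $\|AF\|_U$ for some cell, whose prime we now call $q$. Choose extremal intervals, frequencies and phases in this norm at each point $y'$. Substitute $y'=yqe^{u/R}$ with $|u|\le1$, and fix $u$ by the pigeonhole principle. We obtain intervals $J(\cdot)$, frequencies $\beta(\cdot)$ and a $1$-bounded function $c(\cdot)$ such that
\begin{equation}
\label{unf}
\Big|\E\int g(q)c(yq)v(y)\,R\sum_{n\in I_y,\ qn\in J(yq)}\frac{e((\alpha_y-q\beta(yq))n)}{n}\,\frac{dy}{y}\Big|
\end{equation}
is large.

\emph{Step 2.} Let $V(y,\alpha)=R\sum_{n\in I_y}g(n)e(-\alpha n)/n$. Indicators of intervals have $W$-norm $O(\log H)$ at this scale. Hence there are $\alpha_y$ for which $\int_X^{2X}|V(y,\alpha_y)|^2dy/y$ is large. This integral equals $\langle g,F\rangle$ when $v(y)=V(y,\alpha_y)\one_{X\le y\le2X}$.

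By (\ref{unf}) there is then a cell $[P,eP)$, whose prime we call $p$, and a set of pairs $(y,p)$ of large measure, on which $V(y,\alpha_y)$ is large and $\alpha_y=p\beta(yp)+\sigma R/y$ with $|\sigma|\le\eta^{-O(1)}$. Since $V(y,\cdot)$ is $O(H)$-Lipschitz, we may use the pigeonhole principle to fix $\sigma$ to precision $\eta^{O(1)}$. We then replace $\beta(y')$ by $\beta(y')+\sigma R/y'$. After this change,
$$\E\int_{XP\le yp\le2eXP}|V(y,p\beta(yp))|^2\frac{dy}{y}$$
is large. This is again of the form $\langle g,F\rangle$, with $F$ an average of superpositions over $p$.

Apply (\ref{unf}) once more. We get a cell $[Q,eQ)$ with prime $q$, and new frequencies $\beta'(\cdot)$. Substitute $z=ypq$, and for fixed $z$ write $\alpha_p=\beta'(z/p)$ and $\beta_q=\beta(z/q)$. We find a large $\delta_0$, and a set of $z\in[XPQ,2e^2XPQ]$ of large logarithmic measure, for which
\begin{equation}
\label{K}
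|\E\,c(p)d(q)V(z/pq,p\beta_q)K(p,q)|\ge\delta_0,
\end{equation}
where
$$K(p,q)=R\sum_{n:\,pqn\in J_p}\frac{e((p\beta_q-q\alpha_p)n)}{n}.$$
Here $c$ and $d$ are $1$-bounded and the $J_p\subseteq I_z$ are intervals, all depending on $z$.

\emph{Step 3.} Fix such a $z$ and put $N=z/R$. Apply Proposition \ref{cont}(ii) with $\epsilon=H^{-1/2}$. By (\ref{riem}), we may replace $K(p,q)$ in (\ref{K}) by
$$\widetilde K(p,q)=R\sum_{r\in J_p}\frac{e((\theta'_q-\theta_p)r)}{r}\lesssim\frac{1}{1+N\|\theta_p-\theta'_q\|}.$$
We may also discard those $q$ for which $\E_p|\widetilde K(p,q)|$ is below a small multiple of $\delta_0$. Each remaining $\theta'_q$ lies within $O(1/(\delta_0N))$ of $\theta_p$ with probability $\gtrsim\delta_0$. So these $\theta'_q$ are covered by $O(\delta_0^{-4})$ arcs of length $\delta_0^2/N$.

If $\theta'_q$ lies in the arc centred at $\theta$, then $V(z/pq,pq\theta_q')=e((\theta-\theta'_q)z)V(z/pq,pq\theta)+O(\delta_0^2)$. Moreover, $\widetilde K$ is a bounded average of products of a function of $p$ and a function of $q$. The pigeonhole principle thus gives $\theta_z$ and $1$-bounded functions $c_z,d_z$ for which
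$$\E\,\overline{c_z(p)d_z(q)}\,V(z/pq,pq\theta_z)$$
is positive and $\gtrsim\delta_0^5$.

Integrating over our set of $z$, put $\Psi(r)=R\int c_z(p)d_z(q)\one_{I_z}(r)e(\theta_zr)\,dz/z$. Then $\E\langle g,\Dn_{pq}\Psi\rangle$ is large and $\|\Psi\|_W\lesssim w^2$. By symmetry we may assume $P\le Q$, and we choose $J$ so that $\frac12\log P<Z\le\log P$. Then $Z\ge w/2$, the primes $p,q$ form an initial pair, and $\Phi=\Dn_{pq}\Psi$ is the required test function.
\end{proof}

\section{The proof of Theorem \ref{1}}

Let $\Phi_0=\Phi$, $\delta$ and $J$ be given by Proposition \ref{seed}, and put $Z_j=2^{j-J}(\log X)/100$. We apply Proposition \ref{it} at the heights $Z_0,\ldots,Z_J$, obtaining $\Phi_1,\ldots,\Phi_{J+1}$. We take $w_j\sim Z_j^{1/100}$ for $j<J$, and $w_J\sim\delta^{-C_0}$. Here $C_0$ is a large constant and $C_1$ is large in terms of $C_0$. The widths stay below $4$, the norms stay bounded, and the losses add up to $O(Z_0^{-c}+w_J^{-c})$. Hence
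\begin{equation}
\label{top}
|\E\langle g,\Phi_{J+1}\rangle|\ge\delta/2.
\end{equation}
We shall extract a character from this inequality and then carry it back to $\Phi_0$.

For a primitive character $\chi$ and a multiple $q$ of its conductor, put
$$\xi_{q,\chi}(n)=\varphi(q)^{-1/2}\sum_{a \,(q),\ (a,q)=1}\overline{\chi(a)}e(an/q).$$
A \emph{model of complexity $D$} is a function $G(n)=n^{it}\sum_{q\le D}c_q\xi_{q,\chi}(n)$, with $\chi$ fixed, $|t|\le DR^2$ and $\sum|c_q|^2\lesssim1$. On $I_y$, the function $n^{it}$ is $e(tn/2\pi y)$ times a function of variation $O(|t|/R^2)$. Thus $\|G\|_W\lesssim D^{O(1)}$. Also, $G(mn)=\chi(m)m^{it}G(n)$ if $m$ has no prime factor up to $D$.

Consider one step $\Phi\mapsto\Phi'$ of the recursion and a model $G$ of moderate complexity. Put $a_S=a_S(\chi,t)=\E\,\zeta_S\overline{\chi(m_S)}m_S^{-it}$, the cells being fixed. Let $F$ be tame at a high scale. Lemma \ref{samp} applied to $F\overline G$ gives $\E\langle\Delta_SF,G\rangle\approx\overline{a_S}\langle F,G\rangle$. Lemma \ref{pair} likewise gives $\E\langle\Dn_mF,G\rangle\approx\E\chi(m)m^{it}\langle F,G\rangle$ for $m=p_*q_*$. Furthermore, $\langle F^T,G\rangle\approx\langle A_TF,G\rangle=a_T\langle F,G\rangle$. Combining these facts, we obtain
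\begin{equation}
\label{eig}
\langle\Psi'_T,G\rangle\approx\lambda_Ta_T\,\E\langle\Phi,G\rangle,\qquad\E\langle\Phi',G\rangle\approx\psi(\Lambda)\,\E\langle\Phi,G\rangle.
\end{equation}
Here $\Lambda=\Lambda(\chi,t)$ is the average of $|a_l|^2$ over the cell of a new index, and $\psi(x)=\sum_T\lambda_Tx^{|T|}$. By (\ref{lam}), $\psi(x)$ is the probability of at least $2k/3$ successes in $k$ trials of probability $x$. Thus
\begin{equation}
\label{psi}
0\le\psi(x)\le\min(1,\ 3x/2,\ 2^kx^{2k/3}).
\end{equation}

\begin{lema}
\label{model}
Let $\tau$ be small with $1/\tau$ moderate, and let $G$ be a model of moderate complexity. Suppose $G$ has a local coefficient of size at least $\tau$, with frequency $\alpha$, on a window $I_y$ at a high scale. Then $|t|\le\tau^{-4}R^2$, and $\|\alpha-a/q\|\le\tau^{-4}R^2/y$ for some $a$ and some $q\le\tau^{-4}$ with $c_q\neq0$.
\end{lema}

\begin{proof}
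By partial summation and van der Corput's second derivative test, the sum $R\sum_{n\in J}n^{it-1}e((a/q-\alpha)n)$ is
$$\lesssim\min\Big(1,\ \frac{(1+|t|/R^2)R}{y\|a/q+t/2\pi y-\alpha\|},\ \frac{|t|^{1/2}}{y}+\frac{R}{|t|^{1/2}}\Big).$$
The fractions $a/q$ are $D^{-2}$-separated, so all but one of them contribute a negligible amount. That one has a coefficient of size $|c_q|\varphi(q)^{-1/2}$. Hence $\varphi(q)\lesssim\tau^{-2}$, and each of the three bounds is $\gtrsim\tau$. The claims follow.
\end{proof}

Let $G_\tau$ be obtained from $G$ by deleting the terms with $q>\tau^{-4}$, and put $G_\tau=0$ if $|t|>\tau^{-4}R^2$. By the lemma, all local coefficients of $G-G_\tau$ at high scales are below $\tau$. The formulas preceding (\ref{eig}) then give
\begin{equation}
\label{trunc}
\E\langle\Phi,G-G_\tau\rangle\lesssim\tau\exp(Z^{1/10}).
\end{equation}
For $\Phi_0$, which is built from superpositions, the bound improves to $O(\tau)$.

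We now look at the last step, so that $Z=(\log X)/100$, $w=w_J$ and $k=w^3$. We may truncate $g$ to $[e^{-4}X,e^4X]$. Put $\tau=\exp(-Z^{1/2})$, $D=\tau^{-12}$ and $T_0=DR^2$. Below, $\sum_\chi\int$ runs over the primitive characters of conductor at most $D$ and over $|t|\le T_0$.

Let $E$ be a set of at most $k$ new indices. Then $\P(m_E=m)\le k!Z^{2k}/m\le Z^{3k}/m$. Also $|A_Eg|\le Z^{3k}$, since the integers involved have $O(w^4)$ prime factors in the new range. Notice that $Z^{3k}=\tau^{-o(1)}$. If $|E|\ge k/3$, then $P_E\ge X^{20}$. In that case Gallagher's inequality \cite{G},
$$\sum_\chi\int\Big|\sum_mc_m\chi(m)m^{it}\Big|^2dt\lesssim\sum_m(D^2T_0+m)|c_m|^2,$$
gives
\begin{equation}
\label{mv}
\sum_\chi\int|a_E|^2dt\lesssim Z^{3k}.
\end{equation}
By the Cauchy-Schwarz inequality, also $\sum_\chi\int|a_T|\,dt\lesssim Z^{3k}$ when $|T|\ge2k/3$.

Let $G_{\chi,t}$ be the model with coefficients $c_q=\langle g,n^{it}\xi_{q,\chi}\rangle$, $q\le D$. The large sieve shows that $\sum|c_q|^2\lesssim1$. Fix a smooth even function $0\le\kappa\le1$, supported in $[-1,1]$, with $\kappa(0)=1$.

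\begin{lema}
\label{major}
If $|T|\ge2k/3$, then all local coefficients at scale $Y=XP_T$ of
$$A_Tg-\frac1{2\pi}\sum_\chi\int\kappa(t/T_0)\,a_T(\chi,t)\,G_{\chi,t}\,dt$$
are $O(\tau)$.
\end{lema}

\begin{proof}
Put $f=A_Tg$ and $\check\kappa(u)=\frac1{2\pi}\int\kappa(t)e^{itu}dt$. By orthogonality of characters, the subtracted function is $\Pi f$, where $\Pi$ is the self-adjoint operator
$$\Pi f(n)=\sum_{q\le D}\ \sum_{a\,(q),\ (a,q)=1}\ \sum_{n'}e\Big(\frac{a(n-n')}{q}\Big)\,T_0\,\check\kappa\Big(T_0\log\frac n{n'}\Big)\frac{f(n')}{n'}.$$
Consider a local coefficient with interval $J$ and frequency $\alpha$. Call $\alpha$ \emph{major} if $\|\alpha-\alpha_0\|\le\tau^{-10}R^2/Y$ for a fraction $\alpha_0$ of denominator at most $\tau^{-10}$. If the coefficient of $\Pi f$ exceeds $\tau$, then that of some $G_{\chi,t}$ exceeds $\tau^2$. In that case $\alpha$ is major by Lemma \ref{model}.

Suppose next that the coefficient of $f$ exceeds $\tau$. Split $T$ into sets $T_1,T_2$ of size at least $k/3$, and put $M=P_{T_1}$ and $N=Y/M$. For at least $\tau^2M$ integers $m\sim M$, the function $A_{T_2}g$ has a coefficient of size at least $\tau/2$ on $J/m$, with frequency $m\alpha$. A proportion $\gtrsim1/R$ of these $m$ lie in one window. After rounding the endpoints of $J/m$ to multiples of $\tau^2N/R$, a further proportion $\gtrsim\tau^4$ share the same interval. By the large sieve, the corresponding $m\alpha$ lie in $O(\tau^{-3})$ arcs of length $R/N$. So $\|h\alpha\|\le R/N$ for $\gtrsim\tau^9M/R$ integers $|h|\lesssim M/R$. Vinogradov's lemma shows again that $\alpha$ is major.

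It remains to treat major $\alpha$. Write $F=\one_Je(\alpha n)=e(\alpha_0n)\phi(n)$, where $\phi$ has variation $O(\tau^{-10}R)$. Recall that $Y\ge X^{20}$. We use partial summation for the fractions $a/q\ne\alpha_0$, and comparison with an integral for $\alpha_0$. For $n\sim Y$ this gives
$$\Pi F(n)=e(\alpha_0n)\int\check\kappa(u)\phi(ne^{-u/T_0})\,du+O(X^{-10}).$$
As $\int\check\kappa=1$, we deduce that $R\sum_{n\sim Y}|F-\Pi F|/n\lesssim\tau^{-10}R^2/T_0=\tau^2$. Hence $R|\langle f-\Pi f,F\rangle|=R|\langle f,F-\Pi F\rangle|\lesssim Z^{3k}\tau^2\le\tau$.
\end{proof}

\begin{lema}
\label{large}
We have $\sum_\chi\int\psi(\Lambda)\,dt\lesssim w^4$.
\end{lema}

\begin{proof}
Averaging (\ref{mv}) over the cells gives $\sum_\chi\int\Lambda^{k/3}\lesssim Z^{3k}$. By (\ref{psi}), the region $\Lambda\le Z^{-20}$ therefore contributes $O(1)$.

For the rest we use a form of the Halász-Montgomery inequality for primes (compare \cite[Lemma 11]{MR}). Let $(\chi_i,t_i)$ be at most $Z^{30}$ pairs, with $|t_i-t_j|\ge1$ whenever $i\neq j$ and $\chi_i=\chi_j$. We claim that for the left endpoint $P$ of any new cell,
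\begin{equation}
\label{hm}
\sum_{P\le p\le3P}\Big|\sum_ib_i\chi_i(p)p^{it_i}\Big|^2\lesssim\frac{P}{\log P}\sum_i|b_i|^2.
\end{equation}
Majorise the primes by $\phi(n/P)\sum_{d|n}\rho_d$. Here $\phi$ is a smooth bump function and the $\rho_d$ are Selberg's upper bound sieve weights of level $P^{1/5}$. Thus $|\rho_d|\le3^{\omega(d)}$ and $\sum\rho_d/d\lesssim1/\log P$. Expand the square, dropping the factor $|\chi(n)|^2\le1$ from the block of terms belonging to a single character. We are left with sums
$$\sum_{d|n}\phi(n/P)\chi(n)n^{it},$$
where $|t|\le2T_0$, and $\chi$ is either $1$ or non-principal of modulus at most $D^2$. Split these sums into residue classes.

If $|t|\le P^{1/2}$, comparison with an integral leaves an error $O(D^2P^{1/2})$. The main term vanishes unless $\chi=1$, and then it is $d^{-1}\int\phi(x/P)x^{it}dx$, where the integral is $O(P/(1+t^2))$. If $|t|>P^{1/2}$, the sum is a negligible multiple of $P/d$. This follows from $\log P\ge Z^{0.98}$ and the bound
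$$\sum_{N<n\le N'}(n+u)^{it}\lesssim N\exp\Big(-\frac{c(\log N)^3}{(\log|t|)^2}\Big)\qquad(N'\le2N,\ 0<u\le1,\ |t|\ge N^{1/2}),$$
which is \cite[Theorem 2]{F} for $|t|\ge N$ and van der Corput's test otherwise. This proves (\ref{hm}).

Within its cell, each prime has probability $O(w^4(\log P)/P)$. By duality, and after averaging over the cells, (\ref{hm}) gives $\sum_i\Lambda(\chi_i,t_i)\lesssim w^4$. In particular, a separated set of pairs with $\Lambda>Z^{-20}$ has fewer than $Z^{30}$ elements, so this bound holds for all such sets. The lemma now follows from $\psi(x)\le3x/2$.
\end{proof}

We have $\E\langle g,\Phi_{J+1}\rangle=\sum_T\E\langle A_Tg,\Psi'_T\rangle$. We insert Lemma \ref{major} and then the first formula of (\ref{eig}). The errors of the latter stay negligible after integration, since $\sum_\chi\int|a_T|\lesssim Z^{3k}$. This gives
$$\E\langle g,\Phi_{J+1}\rangle=\frac1{2\pi}\sum_\chi\int\kappa(t/T_0)\,\psi(\Lambda)\,\E\langle G_{\chi,t},\Phi_J\rangle\,dt+O(\exp(-Z_J^{1/3})).$$
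By (\ref{top}) and Lemma \ref{large}, some $G^{(J)}=G_{\chi,t}$ satisfies $|\E\langle\Phi_J,G^{(J)}\rangle|\ge\delta_1$, where $\delta_1=\delta^{5C_0}$.

For $j=J-1,\ldots,0$, let $G^{(j)}=(G^{(j+1)})_{\tau_j}$, with $\tau_j=\exp(-Z_j^{1/2})$. Since $Z_{j+1}=2Z_j$, the complexity of $G^{(j+1)}$ is moderate at height $Z_j$. So (\ref{eig}), (\ref{psi}) and (\ref{trunc}) give
$$|\E\langle\Phi_{j+1},G^{(j+1)}\rangle|\le|\E\langle\Phi_j,G^{(j)}\rangle|+O(\exp(-Z_j^{1/3})).$$
Hence $|\E\langle\Phi_0,G^{(0)}\rangle|\ge\delta_1/2$. We truncate once more, with $\tau=\delta_1^2$, using the improved form of (\ref{trunc}). The resulting model still has correlation at least $\delta_1/4$ with the bounded function $\Phi_0$. Therefore $|t|\le\delta^{-O(1)}R^2$, and $|c_q|\ge\delta^{O(1)}$ for some $q\le\delta^{-O(1)}$. Returning to the untruncated $g$ by partial summation, we find $a$ and $x\sim X$ with
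$$\Big|\sum_{n\le x}g(n)n^{-it}e(-an/q)\Big|\ge\delta^{O(1)}x.$$

Write $n=n_1n_2$, where every prime factor of $n_1$ divides $q$ and $(n_2,q)=1$. The terms with $n_1>K$ contribute $O(q^2K^{-1/2}x)$, so we may fix some $n_1\le\delta^{-O(1)}$. Expanding $e(-an_1n_2/q)$ in characters, we obtain $\chi'$ modulo $q$ and $x'=x/n_1$ with
$$\Big|\sum_{n\le x'}g(n)\chi'(n)n^{-it}\Big|\ge\delta^{O(1)}x'.$$
By Halász's theorem (see \cite{GS2}), the mean of a $1$-bounded multiplicative function $f$ up to $x'$ is
$$\lesssim(1+M)e^{-M}+U^{-1/2}+\frac{\log\log x'}{\log x'},\qquad M=\min_{|u|\le U}\sum_{p\le x'}\frac{1-\text{Re}(f(p)p^{-iu})}{p}.$$
We take $U=\delta^{-O(1)}$ and recall that $\log X\ge\delta^{-C_1}$. It follows that $M\lesssim\log(1/\delta)$ for $f(n)=g(n)\chi'(n)n^{-it}$. Since $\delta\ge\eta^{O(1)}$ and $R=X/H$, this completes the proof of Theorem \ref{1}.

\begin{thebibliography}{99}

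\bibitem{AFKK} N. Alon, W. Fernandez de la Vega, R. Kannan and M. Karpinski, \emph{Random sampling and approximation of MAX-CSPs}, J. Comput. System Sci. 67 (2003).

\bibitem{BHHS} B. Barak, M. Hardt, T. Holenstein and D. Steurer, \emph{Subsampling mathematical relaxations and average-case complexity}, arXiv:0911.5526.

\bibitem{ES} B. Efron and C. Stein, \emph{The jackknife estimate of variance}, Ann. Statist. 9 (1981).

\bibitem{F} K. Ford, \emph{Vinogradov's integral and bounds for the Riemann zeta function}, Proc. London Math. Soc. 85 (2002).

\bibitem{G} P. X. Gallagher, \emph{A large sieve density estimate near $\sigma=1$}, Invent. Math. 11 (1970).

\bibitem{GS2} A. Granville and K. Soundararajan, \emph{Decay of mean values of multiplicative functions}, Canad. J. Math. 55 (2003).

\bibitem{GS} A. Granville and K. Soundararajan, \emph{Large character sums: pretentious characters and the Pólya-Vinogradov theorem}, J. Amer. Math. Soc. 20 (2007).

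\bibitem{HT} R. R. Hall and G. Tenenbaum, \emph{Divisors}, Cambridge University Press, 1988.

\bibitem{MR} K. Matomäki and M. Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. 183 (2016).

\bibitem{MRT2} K. Matomäki, M. Radziwi\l\l{} and T. Tao, \emph{An averaged form of Chowla's conjecture}, Algebra Number Theory 9 (2015).

\bibitem{MRT} K. Matomäki, M. Radziwi\l\l{} and T. Tao, \emph{Fourier uniformity of bounded multiplicative functions in short intervals on average}, Invent. Math. 220 (2020).

\bibitem{MRTTZ} K. Matomäki, M. Radziwi\l\l, T. Tao, J. Teräväinen and T. Ziegler, \emph{Higher uniformity of bounded multiplicative functions in short intervals on average}, Ann. of Math. 197 (2023).

\bibitem{Me} S. Menon, \emph{Improved bounds for multiplicative functions in almost all short intervals}, arXiv:2607.15574.

\bibitem{P} C. Pilatte, \emph{Improved bounds for the Fourier uniformity conjecture}, arXiv:2604.26564.

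\bibitem{T0} T. Tao, \emph{Higher order Fourier analysis}, American Mathematical Society, 2012.

\bibitem{T} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016).

\bibitem{W1} M. N. Walsh, \emph{Local uniformity through larger scales}, Geom. Funct. Anal. 31 (2021).

\bibitem{W2} M. N. Walsh, \emph{Phase relations and pyramids}, arXiv:2304.09792.

\bibitem{W3} M. N. Walsh, \emph{Stability under scaling in the local phases of multiplicative functions}, arXiv:2310.07873.

\end{thebibliography}

\end{document}
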